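\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\IA}{\mathcal I A_\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\SOut}{SOut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Property (T) for automorphism groups of RAAGs]{Property (T) and the first cohomology of automorphism groups of graph groups}
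\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_\Gamma$ be the right-angled Artin group of a finite graph $\Gamma$. First, we determine all graphs for which $H^1(G,\Z)=0$ for every finite-index subgroup $G<\Aut(A_\Gamma)$ containing the Torelli group. We then drop the restriction on $G$: for both $\Aut(A_\Gamma)$ and $\Out(A_\Gamma)$, we show that Kazhdan's property (T) is equivalent to not being virtually indicable, and to an explicit condition on $\Gamma$. This holds for all graphs except those in which a free equivalence class of exactly four vertices is dominated by a non-adjacent vertex outside the class; for these we prove only that the condition is necessary. The main new tool is property (T) for a group of automorphisms of $F_n*H$, where $n\ge5$ and $H$ is any finitely generated group.
\end{abstract}

\maketitle

\section{Introduction}

The two classical examples of automorphism groups of right-angled Artin groups are rigid in high rank: $\GL(n,\Z)$ has Kazhdan's property (T) for $n\ge3$, and so does $\Aut(F_n)$ for $n\ge4$, by the computer-assisted work of Kaluba, Kielak, Nowak, Ozawa and Nitsche \cite{KNO,KKN,Nitsche}. For many other graphs $\Gamma$, the group $\Aut(A_\Gamma)$ is \emph{virtually indicable}: it has a finite-index subgroup $G$ with $H^1(G,\Z)\neq0$, which rules out property (T). The purpose of this paper is to locate the boundary between these two behaviours.

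All graphs are finite and simplicial. Our conditions use the standard preorder on vertices: $v\le w$, read ``$w$ \emph{dominates} $v$'', if $\lk(v)\subset\st(w)$. An equivalence class $X$ of this preorder with at least two vertices is either a clique or has no edges. In the second case it is called \emph{free}, and its vertices have a common link $\lk(X)$. We call a free class \emph{big} if it has at least four vertices.

\subsection{Finite abelianization}
Let $\IA$ be the Torelli group, the kernel of the action of $\Aut(A_\Gamma)$ on $H_1(A_\Gamma)$. Aramayona and Mart\'inez-P\'erez \cite[Theorem 1.1]{AMP} proved that $H^1(G,\Z)=0$ for every finite-index subgroup $G$ containing $\IA$, provided that $A_\Gamma\cong F_{n_1}\times\dots\times F_{n_k}\times\Z^a$ with $n_i\ge3$ and $a\ne2$. We begin by finding all graphs for which this conclusion holds.

For a vertex $x$, let $\cC_x$ be the set of components of $\Gamma-\st(x)$ with at least two vertices. For $D\subset\Gamma$, let $s_x(D)\in\Q^{\cC_x}$ be the sum of those $C\in\cC_x$ that are contained in $D$. Put
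$$V_x=\Q^{\cC_x}\big/\big\langle s_x(D) : D\text{ a component of }\Gamma-\st(y),\ y\le x,\ y\ne x\big\rangle .$$
The first of the following conditions comes from \cite{AMP}, and we keep its name. The second is a reformulation of condition (A2$'$) of Sale \cite{Sale}.
\begin{enumerate}
\item[(B2)] For all distinct vertices $v\le w$ there is a vertex $u\neq v,w$ with $v\le u\le w$.
\item[(B3)] For every vertex $x$, the space $V_x$ is spanned by the image of $s_x(\Gamma)$.
\end{enumerate}

\begin{theorem}\label{thm:torelli}
For any graph $\Gamma$, the following are equivalent:
\begin{itemize}
\item[i)] $H^1(G,\Z)=0$ for every finite-index subgroup $G<\Aut(A_\Gamma)$ containing $\IA$;
\item[ii)] $\Gamma$ satisfies (B2) and (B3), and every vertex that dominates no other vertex is adjacent to all other vertices.
\end{itemize}
The analogue of i) for $\Out(A_\Gamma)$ is equivalent to (B2) and (B3) alone.
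\end{theorem}

The obstructions here are those of \cite{AMP} and \cite{Sale}; the point of the theorem is that there are no others.

\subsection{Property (T)}
Our main result concerns all finite-index subgroups. Following \cite{GPR}, a \emph{separating intersection of links} (SIL) is a triple $(x,y,Z)$, where $x,y$ are distinct non-adjacent vertices and $Z$ is a component of $\Gamma-(\lk(x)\cap\lk(y))$ containing neither of them. Write $\partial Z$ for the set of vertices outside $Z$ that have a neighbour in $Z$. We introduce two more conditions.
\begin{enumerate}
\item[(B4)] For every SIL $(x,y,Z)$ there is a big class $Y$ with $$\partial Z\subset\lk(Y)\subset\lk(x)\cap\lk(y).$$
\item[(B5)] For all distinct non-adjacent vertices $x,y$ there is a big class $Y$ with $\lk(Y)\subset\lk(x)\cap\lk(y)$.
\end{enumerate}
Call $\Gamma$ \emph{exceptional} if it has a free class $X$ of exactly four vertices which is dominated by a vertex outside $X\cup\lk(X)$.

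\begin{theorem}\label{thm:main}
Let $\Gamma$ be a graph that is not exceptional. The following are equivalent:
\begin{itemize}
\item[i)] $\Out(A_\Gamma)$ has property (T);
\item[ii)] $\Out(A_\Gamma)$ is not virtually indicable;
\item[iii)] $\Gamma$ satisfies (B2), (B3) and (B4).
\end{itemize}
The same holds for $\Aut(A_\Gamma)$, with (B5) added to iii). For both groups, the implications i) $\Rightarrow$ ii) $\Rightarrow$ iii) hold for exceptional graphs as well.
\end{theorem}

Sale \cite[Question 1]{Sale} asked for which graphs $\Out(A_\Gamma)$ has property (T), and answered the question when $\Gamma$ has no SIL. Using the largeness results of Guirardel and Sale \cite{GS}, he also answered it when $\Gamma$ has no free class. Among graphs with a SIL, the only positive cases listed in \cite[Section 1.1]{Sale} are the free groups. Theorem \ref{thm:main} answers Sale's question for all non-exceptional graphs. For these it also answers \cite[Problem 1.5]{AMP}, which asks about property (T) and virtual indicability of $\Aut(A_\Gamma)$ for the graphs with (B2) not covered by \cite[Theorem 1.1]{AMP}.

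\begin{example}
If $n\ge5$ and $\Delta$ is a triangle or a pentagon, then $\Aut(F_n*A_\Delta)$ has property (T). On the other hand, the graph defining the free product of three copies of $F_5\times F_5$ meets none of the obstructions listed in \cite[Section 1.1]{Sale}, but it violates (B4).
\end{example}

\subsection{Free products}
The main step in the proof has nothing to do with graphs. Given a group $H$ and a basis $x_1,\dots,x_n$ of $F_n$, let $E_n(H)<\Aut(F_n*H)$ be generated by $\SAut(F_n)$ and the automorphisms $x_i\mapsto x_ih$ and $x_i\mapsto hx_i$, for $h\in H$. Each of these fixes $H$ pointwise, as well as the other $x_j$.

\begin{theorem}\label{thm:free}
If $n\ge5$ and $H$ is finitely generated, then $E_n(H)$ has property (T).
\end{theorem}

The only numerical input is the Kazhdan constant for $\SAut(F_5)$ found in \cite{KNO}. In particular, taking $H$ trivial recovers property (T) for $\Aut(F_n)$, $n\ge6$, proved in \cite{KKN}, with no further machine computation. We have no comparable constant for $\SAut(F_4)$. This is why the exceptional graphs are excluded, and we leave them open:

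\begin{problem}
Does Theorem \ref{thm:main} hold for exceptional graphs? In particular, does $\Out(F_4*\Z^3)$ have property (T)?
\end{problem}

Section \ref{s:defs} collects definitions and known results, and Section \ref{s:torelli} proves Theorem \ref{thm:torelli}. In Section \ref{s:T} we prove Theorem \ref{thm:free} and the implication iii) $\Rightarrow$ i) of Theorem \ref{thm:main}. Section \ref{s:indic} proves ii) $\Rightarrow$ iii).

\section{Definitions}\label{s:defs}

\subsection{Graphs}
We identify a set $D$ of vertices with the full subgraph that it spans, and write $A_D$ for the subgroup that it generates. We write $v\sim w$ if $v\le w\le v$, and $[v]$ for the class of $v$. A vertex is \emph{thin} if its class has one element. Under (B2), no class has exactly two elements.

A vertex $u\notin\st(x)$ satisfies $u\le x$ exactly when $\{u\}$ is a component of $\Gamma-\st(x)$. Since $y\le x$ implies $\st(y)\subset\st(x)\cup\{y\}$, we obtain:
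\begin{equation}\label{eq:refine}
\parbox{0.8\textwidth}{if $y\le x$, then every component of $\Gamma-\st(x)$ other than $\{y\}$ lies in a single component of $\Gamma-\st(y)$.}
\end{equation}

\subsection{Automorphisms of right-angled Artin groups}
Automorphisms are composed as functions. A \emph{letter} is a vertex or the inverse of a vertex. For a letter $e$ and an element $g$, we write $t_e(g)$ for the map $e\mapsto eg$ that fixes the other generators, whenever this is an automorphism. If $v\le w$ are distinct, the maps $t_{v^{\pm1}}(w)$ are the \emph{transvections} with \emph{multiplier} $w$ and \emph{support} $\{v\}$.

We write $c_{w,D}$ for the map which sends $v\mapsto w^{-1}vw$ for $v\in D$ and fixes the other vertices. If $D$ is a component of $\Gamma-\st(w)$, this is a \emph{partial conjugation}, with multiplier $w$ and support $D$. The partial conjugations with multiplier $w$ commute, and their product is the inner automorphism $\ad_w=c_{w,\Gamma}$.

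By work of Servatius and Laurence \cite{Servatius,Laurence}, the transvections and partial conjugations generate a finite-index subgroup $\SAut^0(A_\Gamma)$ of $\Aut(A_\Gamma)$. We refer to them as the \emph{generators}, and write $\SOut^0(A_\Gamma)$ for the image of this subgroup in $\Out(A_\Gamma)$.

\subsection{Day's presentation}
Let $\cL$ be the set of letters. A Whitehead automorphism of \emph{type (1)} is one that permutes $\cL$. One of \emph{type (2)} is denoted $(A,a)$, where $A\subset\cL$, $a\in A$ and $a^{-1}\notin A$. It fixes $a$, and for every other vertex $v$ it multiplies $v$ by $a$ on the right if $v\in A$, and by $a^{-1}$ on the left if $v^{-1}\in A$. We apply $\le$, $\sim$ and $\st$ to letters through their underlying vertices.

If $(A,a)$ is an automorphism, then the vertices $v\notin\st(a)$ with $v,v^{-1}\in A$ form a union of components of $\Gamma-\st(a)$, and $v\le a$ whenever exactly one of $v^{\pm1}$ lies in $A$ \cite[Lemma 2.5]{Day}. We need only the following form of the relations; the full list is reproduced in \cite[Section 2]{AMP}.

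\begin{theorem}[\cite{Day}]\label{thm:day}
$\Aut(A_\Gamma)$ has a presentation whose generators are the Whitehead automorphisms, and in which every relation has one of these forms:
\begin{enumerate}
\item[(R1)] $(A,a)^{-1}=(A-a+a^{-1},a^{-1})$;
\item[(R2)] $(A,a)(B,a)=(A\cup B,a)$, where $A\cap B=\{a\}$;
\item[(R3,9)] two automorphisms of type (2) commute;
\item[(R4)] $(B,b)(A,a)(B,b)^{-1}=(A,a)(B-b+a,a)$, where $b\le a$, $b\ne a^{\pm1}$;
\item[(R5)] $(A-a+a^{-1},b)(A,a)=(A-b+b^{-1},a)\sigma_{a,b}$, where $a\sim b$, $b\neq a^{\pm1}$, and $\sigma_{a,b}$ is given by $a\mapsto b^{-1}$, $b\mapsto a$;
\item[(R6)] $\sigma(A,a)\sigma^{-1}=(\sigma A,\sigma a)$, where $\sigma$ has type (1);
\item[(R7)] a relation among automorphisms of type (1);
\item[(R10)] $(A,a)(\cL-b^{-1},b)(A,a)^{-1}=(\cL-a^{-1},a)(\cL-b^{-1},b)$, where $b\le a$, $b\ne a^{\pm1}$.
\end{enumerate}
\end{theorem}

\subsection{Torelli group}
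A \emph{$\tau$-map} is an automorphism $t_v([u,w])$, where $u,v,w$ are distinct, $v\le u,w$, and $u,w$ are not adjacent. In this situation $v$ is adjacent to neither $u$ nor $w$, and $(u,w,\{v\})$ is a SIL.

\begin{theorem}[{\cite[Theorem B]{Day2}}]\label{thm:IA}
$\IA$ is generated by the partial conjugations and the $\tau$-maps. In particular, $\IA<\SAut^0(A_\Gamma)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{AMP}}]\label{thm:amp}
If $\Gamma$ satisfies (B2), then $\Aut(A_\Gamma)/\IA$ has property (T). Otherwise $\SAut^0(A_\Gamma)/\IA$ surjects onto $\Z$.
\end{theorem}

\subsection{Property (T)}
We use the following facts from \cite{BHV}. Property (T) passes to quotients and extensions, and is a commensurability invariant. A central extension of a group with (T) has (T) if its abelianization is finite \cite[Theorem 1.7.11]{BHV}. A countable group has (T) if and only if all its affine isometric actions on Hilbert spaces have fixed points, and an action with bounded orbits has a fixed point. For $k\ge3$, the groups $\SL(k,\Z)$ and $\Z^k\rtimes\SL(k,\Z)$ have (T).

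\begin{theorem}[{\cite[Theorem 1]{KNO}, \cite{Nitsche}}]\label{thm:kno}
$\SAut(F_4)$ and $\SAut(F_5)$ have property (T). Moreover, in a unitary representation of $\SAut(F_5)$ without non-zero invariant vectors, every vector $\zeta$ satisfies $\|\rho\zeta-\zeta\|\ge0.18\,\|\zeta\|$ for some $\rho=t_e(f)$, where $e,f$ are letters with $f\ne e^{\pm1}$.
\end{theorem}

\section{Proof of Theorem \ref{thm:torelli}}\label{s:torelli}

Let $y\le x$ be distinct vertices, let $D$ be a component of $\Gamma-\st(y)$ with $x\notin D$, and put $t=t_y(x)$. By \eqref{eq:refine}, $c_{x,D}$ is a product of partial conjugations with multiplier $x$. Both sides of the identity
\begin{equation}\label{eq:basic}
t^m\,c_{y,D}\,t^{-m}=c_{y,D}\,c_{x,D}^{\,m}\qquad(m\in\Z)
\end{equation}
conjugate $D$ by $yx^m$ and fix the other vertices. We call $c_{x,D}$ \emph{basic} if it arises in this way from a vertex $y$ that is not thin.

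\begin{lemma}\label{lem:basic}
Assume (B2) and (B3). Every partial conjugation with multiplier $x$ has a non-zero power in the abelian group generated by $\ad_x$ and the basic automorphisms $c_{x,D}$.
\end{lemma}

\begin{proof}
We first show that, for every $y\le x$ with $y\ne x$, there is a non-thin vertex $y'\ne x,y$ with $y\le y'\le x$. Non-thin classes have at least three elements, so it is enough to find a non-thin class between $y$ and $x$. If $x$ is not thin, take $[x]$. Otherwise take a maximal class other than $[x]$ between $y$ and $x$; by (B2), it is not a single vertex.

Suppose that $\{y\}$ is a component of $\Gamma-\st(x)$. Then $y\notin\st(y')$, because $\lk(y')\subset\st(x)$. So $\{y\}$ is a component of $\Gamma-\st(y')$, and $c_{x,\{y\}}$ is basic.

We may therefore work modulo the one-vertex components, where $c_{x,D}$ and $\ad_x$ correspond to $s_x(D)$ and $s_x(\Gamma)$. By (B3), it remains to express $s_x(D)$ in terms of $s_x(\Gamma)$ and basic elements, where $D$ is a component of $\Gamma-\st(y)$ and $y\le x$, $y\neq x$. By \eqref{eq:refine}, $s_x(D)$ is a sum of terms $s_x(D')$, with $D'$ a component of $\Gamma-\st(y')$. All such $D'$ except at most one avoid $x$, and so give basic elements. Since $\sum_{D'}s_x(D')=s_x(\Gamma)$, the lemma follows.
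\end{proof}

The next proposition gives a short proof of Sale's obstruction \cite{Sale}, by the method of \cite[Theorem 1.6]{AMP}.

\begin{proposition}\label{prop:hom}
There is a homomorphism $\SAut^0(A_\Gamma)\to V=\bigoplus_xV_x$ that sends each partial conjugation $c_{x,C}$ to the image of $s_x(C)$ in $V_x$.
\end{proposition}

\begin{proof}
An automorphism $\sigma$ of type (1) induces a graph automorphism $\bar\sigma$. If $\sigma(x)=\bar\sigma(x)^{\varepsilon}$, we let $\sigma$ send $C\in\cC_x$ to $\varepsilon\,\bar\sigma(C)$. This defines a linear action on $V$. We claim that
$$\sigma\mapsto(0,\sigma),\qquad (A,x^{\varepsilon})\mapsto(\varepsilon\, s_x(A),1)$$
defines a homomorphism $\Aut(A_\Gamma)\to V\rtimes\GL(V)$. Its restriction to $\SAut^0(A_\Gamma)$ is then the required map.

Note that for $C\in\cC_x$, the set $A$ contains either all of $C\cup C^{-1}$ or none of it. Relations (R1), (R2), (R3,9), (R6) and (R7) are clearly respected. In (R4), let $x$ and $y$ be the vertices underlying $a$ and $b$. By \eqref{eq:refine}, $s_x(B-b+a)$ is a sum of terms $s_x(D)$ with $D$ a component of $\Gamma-\st(y)$, so it vanishes in $V_x$. The same argument applies to $s_x(\Gamma)$ in (R10).

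Finally consider (R5). If $x$ is not thin, then \eqref{eq:refine} gives $\cC_x=\cC_y$ for all $y\sim x$, so $V_x=0$. It is therefore enough to see that $\sigma_{a,b}$ acts trivially on $V_x$ when $x$ is thin. It fixes $x$, and we may treat $a,b$ as vertices. Suppose that $a\in C\in\cC_x$. Then $b\notin\st(x)$, since $a\sim b$ and $b\ne x$. A neighbour of $a$ in $C$ lies in $\st(b)$, so $b\in C$. By symmetry, $\bar\sigma_{a,b}$ preserves every $C\in\cC_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
If (B2) fails, then $\SOut^0(A_\Gamma)$ surjects onto $\Z$ by Theorem \ref{thm:amp}. If (B3) fails at $x$, then Proposition \ref{prop:hom} gives a non-zero homomorphism to $V_x/\langle s_x(\Gamma)\rangle$. It kills $\Inn(A_\Gamma)$, so we reach the same conclusion. If $x$ dominates no other vertex and $\st(x)\ne\Gamma$, then $V_x=\Q^{\cC_x}\ne0$, so $\SAut^0(A_\Gamma)$ surjects onto $\Z$. Thus the conditions are necessary.

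Conversely, assume (B2) and (B3). Let $G$ be a finite-index subgroup of $\Aut(A_\Gamma)$ containing $\IA$, and let $f:G\to\Z$ be a homomorphism. Choose $m\ge1$ so that $G$ contains the $m$-th power of every transvection.

In the case of $\Out(A_\Gamma)$ we are given that $f(\ad_x)=0$ for all $x$. This also holds under ii): either $\ad_x=1$, or $x$ dominates some $y\ne x$, and then $t_y(x)^m$ conjugates $\ad_y$ to $\ad_{yx^m}$. By \eqref{eq:basic}, $f$ kills the basic automorphisms. Hence it kills all partial conjugations, by Lemma \ref{lem:basic}.

Now let $t_v([u,w])$ be a $\tau$-map and let $F=\langle u,w\rangle$. The map $g\mapsto f(t_v(g))$ is a homomorphism on $[F,F]$. It is invariant under conjugation by $F$, because $c_{u,\{v\}}\,t_v(g)\,c_{u,\{v\}}^{-1}=t_v(ugu^{-1})$, and likewise for $w$. Since $[u^m,w^m]\equiv[u,w]^{m^2}$ modulo $[F,[F,F]]$, we get
$$m^2f\big(t_v([u,w])\big)=f\big([t_v(u)^m,t_v(w)^m]\big)=0.$$
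By Theorem \ref{thm:IA}, $f$ factors through $G/\IA$. This group has property (T) by Theorem \ref{thm:amp}, so $f=0$.
\end{proof}

\section{Kazhdan's property (T)}\label{s:T}

\subsection{Pairs of subgroups}
Given a unitary representation of a group $G$ and a subgroup $B$, let $P_B$ be the orthogonal projection onto the $B$-invariant vectors, and put
$$d_B(\xi)=\|\xi-P_B\xi\|^2.$$
If $B$ has (T) and $(\xi_i)$ is a sequence of almost invariant unit vectors, then $d_B(\xi_i)\to0$, so $(P_B\xi_i)$ is almost invariant too. Consequently, a countable group $G$ has (T) as soon as it has a subgroup $B$ with (T) such that $d_G(\xi_i)\to0$ for every almost invariant sequence of $B$-invariant unit vectors.

The next two lemmas are a variant of the angle criteria of \cite{DJ,EJ}.

\begin{lemma}\label{lem:two}
Let $G=\langle B_1,B_2\rangle$ and $0\le c<1$. Suppose that, in some unitary representation, $d_{B_2}(P_{B_1}\xi)\le c\,d_{B_1}(\xi)$ for all $B_2$-invariant $\xi$. Then $d_{B_1}(\xi)\ge(1-c)\,d_G(\xi)$ for all such $\xi$.
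\end{lemma}

\begin{proof}
On the $B_2$-invariant vectors, $T=P_{B_2}P_{B_1}$ is a positive contraction, and $d_{B_1}(\xi)=\langle(1-T)\xi,\xi\rangle$. The hypothesis says that $T-T^2\le c(1-T)$, so the spectrum of $T$ lies in $[0,c]\cup\{1\}$. The vectors fixed by $T$ are exactly the $G$-invariant ones.
\end{proof}

Fix a subgroup $\cA<G$; in the applications it is the image of $\SAut(F_n)$. We say that $\Lambda<G$ \emph{detects $G$ with constant $a>0$} if $d_\Lambda(\xi)\ge a\,d_G(\xi)$ for every $\cA$-invariant vector in every unitary representation of $G$. This property survives passing to a quotient of $G$, and enlarging $\Lambda$ inside $G$.

\begin{lemma}\label{lem:angle}
Let $G$ be generated by subgroups $G_1,G_2$ with property (T), both containing $\cA$. Suppose that $\Lambda_i<G_i$ detects $G_i$ with constant $a_i\le 1$, that $\Lambda_2$ normalizes $\Lambda_1$, and that $a_1+a_2>1$. Then $G$ has property (T).
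\end{lemma}

\begin{proof}
Let $\xi$ be $G_2$-invariant, and put $\xi'=P_{G_1}\xi$. Both vectors are $\cA$-invariant, and $P_{\Lambda_1}\xi$ is $\Lambda_2$-invariant. Therefore
$$a_2\,d_{G_2}(\xi')\le d_{\Lambda_2}(\xi')\le\|\xi'-P_{\Lambda_1}\xi\|^2=d_{G_1}(\xi)-d_{\Lambda_1}(\xi)\le(1-a_1)\,d_{G_1}(\xi).$$
Lemma \ref{lem:two}, with $c=(1-a_1)/a_2$, bounds $d_G(\xi)$ by a constant multiple of $d_{G_1}(\xi)$. The latter tends to $0$ along almost invariant sequences.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}
Let $n\ge4$ and $\cA=\SAut(F_n)$. In this subsection $\cL=\{x_1^{\pm1},\dots,x_n^{\pm1}\}$, and we write $\bar e=e^{-1}$. The signed permutations of determinant $1$ lie in $\cA$ and act transitively on the pairs $(e,f)$ of letters with $f\ne e,\bar e$.

For $v\in H^{\cL}$, let $t(v)=\prod_et_e(v_e)$ be the automorphism $e\mapsto v_{\bar e}^{-1}ev_e$. These automorphisms form a subgroup $K\cong H^\cL$, and $E_n(H)=\langle\cA,K\rangle$. A homomorphism $H\to H'$ induces a homomorphism $E_n(H)\to E_n(H')$. For $R\subset\{1,\dots,n\}$, let $K_R<K$ be the product of the factors indexed by the letters $x_i^{\pm1}$ with $i\in R$.

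Let $\rho_{ef}=t_e(f)$, where $f\ne e,\bar e$. Evaluating on the letters gives
\begin{equation}\label{eq:slide}
v_e=v_f\quad\Longrightarrow\quad\rho_{ef}\,t(v)\,\rho_{ef}^{-1}=t(v'),
\end{equation}
where $v'_e=v_{\bar f}$ and $v'_g=v_g$ for $g\neq e$. Relations of this kind were used by Gersten \cite{Gersten} to study actions on CAT(0) spaces. One also appears, as the ``absorption property'', in the criterion of Sauer and Schesler \cite{SS}, which builds on \cite{Nitsche2} and gives property (T) in sufficiently large rank.

Fix a unitary representation of $E_n(H)$ and an $\cA$-invariant vector $\xi$. Let $P_e$ and $P_{ef}$ be the projections associated with the subgroups $\{t_e(h):h\in H\}$ and $\{t_e(h)t_f(h):h\in H\}$. The $P_g$ commute with each other and with $P_{ef}$, and $P_{ef}P_e=P_{ef}P_f=P_eP_f$. Hence
\begin{equation}\label{eq:sandwich}
P_eP_f\le P_{ef}\le P_eP_f+(1-P_e)(1-P_f).
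\end{equation}
For $J\subset\cL$ put
$$m(J)=\Big\|\prod_{g\in J}(1-P_g)\prod_{g\notin J}P_g\ \xi\Big\|^2,$$
so that $d_K(\xi)=\sum_{J\ne\varnothing}m(J)$. The key observation is that this mass cannot concentrate on small sets.

\begin{lemma}\label{lem:flat}
If $J\ne\varnothing$ and $f,\bar f\notin J$, then $m(J)\le m(J\cup\{f,\bar f\})$. Consequently $d_{K_R}(\xi)\ge(1-2^{-|R|})\,d_K(\xi)$ for every $R$.
\end{lemma}

\begin{proof}
Write $J=J_0\sqcup\{e\}$. Let $Q$ be the product of the $1-P_g$ with $g\in J_0$ and of the $P_g$ with $g\notin J\cup\{f,\bar f\}$. By \eqref{eq:slide}, conjugation by $\rho_{ef}$ fixes $Q$, takes $P_{ef}$ to $P_f$, and takes $P_{\bar f}$ to $P_{e\bar f}$. As $\rho_{ef}\xi=\xi$, we get
$$\|(1-P_{ef})P_{\bar f}\,Q\xi\|^2=\|(1-P_f)P_{e\bar f}\,Q\xi\|^2.$$
By \eqref{eq:sandwich}, the left side is at least $m(J)+m(J_0\cup\{f\})$, and the right side is at most $m(J_0\cup\{f\})+m(J\cup\{f,\bar f\})$. This proves the first statement.

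The difference $d_K(\xi)-d_{K_R}(\xi)$ is the total mass of the non-empty sets $J$ that contain no $x_i^{\pm1}$ with $i\in R$. Adding pairs $\{x_i,\bar x_i\}$ with $i\in R$ to such a set produces $2^{|R|}$ sets, each of mass at least $m(J)$. Different sets $J$ produce disjoint families, so the difference is at most $2^{-|R|}d_K(\xi)$.
\end{proof}

\begin{proposition}\label{prop:detect}
For any group $H$, the subgroup $K$ detects $E_5(H)$ with constant $\frac7{10}$. Hence, for $R\neq\varnothing$, the subgroup $K_R$ detects it with constant $\frac7{10}(1-2^{-|R|})$.
\end{proposition}

\begin{proof}
Let $\xi$ be $\cA$-invariant and let $\eta=P_K\xi$. There are $40$ unordered pairs $\{e,f\}$ with $f\ne e,\bar e$, and by symmetry they all have the same mass. Each gives $2^3$ sets of at least that mass, by adding pairs $\{x_i,\bar x_i\}$ for the three remaining indices. These $320$ sets are distinct, so $m(\{e,f\})\le d_K(\xi)/320$.

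Let $K_{ef}=\{t(v):v_e=v_f\}$ and $\eta'=P_{K_{ef}}\xi$. Since $P_{K_{ef}}=P_{ef}\prod_{g\ne e,f}P_g$, inequality \eqref{eq:sandwich} gives $\|\eta-\eta'\|^2\le m(\{e,f\})$.

Let $\sigma\in\cA$ be the signed permutation $e\mapsto\bar f$, $f\mapsto e$. It fixes $\eta$. The element $\gamma=\rho_{ef}^{-1}\sigma$ is given by $e\mapsto\bar f$, $f\mapsto e\bar f$, and has order $3$. Both $\sigma$ and $\rho_{ef}$ conjugate $K_{ef}$ to $K_{e\bar f}$, so $\gamma$ normalizes $K_{ef}$ and fixes $\eta'$. Thus
$$\|\rho_{ef}\eta-\eta\|^2=\|(\gamma-1)(\eta-\eta')\|^2\le3\,\|\eta-\eta'\|^2\le\tfrac3{320}\,d_K(\xi).$$
Applying Theorem \ref{thm:kno} to $\eta-P_\cA\eta$, we obtain
$$d_\cA(\eta)\le\frac{3}{320\cdot0.18^2}\,d_K(\xi)\le\frac3{10}\,d_K(\xi).$$
Now use Lemmas \ref{lem:two} and \ref{lem:flat}.
\end{proof}

We next treat cyclic $H$. As in Burger's proof of relative property (T) for $\Z^2\rtimes\SL(2,\Z)$ \cite{Burger}, the idea is to test a spectral measure against a scale-invariant function.

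\begin{lemma}\label{lem:cyclic}
$E_5(\Z)$ has property (T).
\end{lemma}

\begin{proof}
Let $h$ generate $H=\Z$, and write elements of $H^\cL$ additively. The element $z=\prod_et_e(h)$, which conjugates $F_5$ by $h$, is central. By \eqref{eq:slide}, $t_e(h)t_f(h)$ is conjugate to $t_f(h)$. So the abelianization of $E_5(\Z)$ is a quotient of that of $\cA$, and is finite. It therefore suffices to prove (T) for $E_5(\Z)/\langle z\rangle$.

Let $\xi$ be an $\cA$-invariant unit vector in a representation of this quotient. Let $\mu$ be its joint spectral measure for the commuting unitaries $t_{x_1}(h),\dots,t_{x_5}(h)$. We write points of $(\mathbb R/\Z)^5$ as $(\theta_1,\dots,\theta_5)$, with $\theta_i\in(-\frac12,\frac12]$. All pairs $(\theta_i,\theta_j)$ with $i\ne j$ have the same law, since $\xi$ is invariant under even permutations.

Let $v$ have $v_{x_1}=a$, $v_{x_2}=b$ and all other entries $0$, and put $\phi(a,b)=\langle t(v)\xi,\xi\rangle$. Conjugate $t(v)$ successively by $\rho_{g\bar x_1}$, for all letters $g\ne x_1,\bar x_1,x_2$. By \eqref{eq:slide}, this replaces each of these entries $v_g$ by $a$. Multiplying by $z^{-a}$ then leaves the entry $-a$ at $\bar x_1$, the entry $b-a$ at $x_2$, and $0$ elsewhere. Finally, conjugate by the inversion of $x_1$ and $x_3$. We find that $\phi(a,b)=\phi(-a,b-a)$. So if $\theta_0\in(-\frac12,\frac12]$ represents $-\theta_1-\theta_2$, then $(\theta_0,\theta_2)$ has the same law as $(\theta_1,\theta_2)$. By symmetry, so does $(\theta_0,\theta_1)$.

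For real numbers $s,t$, let $\psi(s,t)$ be $2$ if $st>0$, $-1$ if $st<0$, $\frac12$ if exactly one of $s,t$ is zero, and $0$ if both are. Put $I=\int\psi(\theta_1,\theta_2)\,d\mu$. For three reals with sum zero, the values of $\psi$ on the three pairs add up to zero. This applies to $\theta_0,\theta_1,\theta_2$ whenever $|\theta_1|,|\theta_2|<\frac14$. Since $\psi\le2$, it follows that
$$3I\le12\,\mu\big(|\theta_1|\ge\tfrac14\big)\le6\,\|t_{x_1}(h)\xi-\xi\|^2.$$
On the other hand, suppose that $p$ of the numbers $\theta_1,\dots,\theta_5$ are positive and $q$ are negative, with $r=p+q\ge1$. Then
$$\sum_{1\le i<j\le5}\psi(\theta_i,\theta_j)=p(p-1)+q(q-1)-pq+\frac{r(5-r)}2\ge\frac{r(6-r)}4\ge\frac54.$$
Hence $10I\ge\frac54\mu(\theta_1\ne0)$. Combining the two estimates,
$$\|(1-P_{x_1})\xi\|^2=\mu(\theta_1\neq0)\le16\,\|t_{x_1}(h)\xi-\xi\|^2.$$
By symmetry $d_K(\xi)\le160\,\|t_{x_1}(h)\xi-\xi\|^2$. Proposition \ref{prop:detect} now shows that $d_{E_5(\Z)}$ tends to $0$ along almost invariant sequences of $\cA$-invariant unit vectors.
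\end{proof}

\begin{proposition}\label{prop:E5}
If $H$ is finitely generated, then $E_5(H)$ has property (T).
\end{proposition}

\begin{proof}
We use induction on the number of generators. If $H$ is cyclic, $E_5(H)$ is a quotient of $E_5(\Z)$. Otherwise write $H=\langle H_1,H_2\rangle$, where $H_1$ and $H_2$ have fewer generators. The images $G_i$ of $E_5(H_i)$ generate $E_5(H)$. Let $\Lambda_1$ be the image of $K_{\{1,2\}}<E_5(H_1)$, and let $\Lambda_2$ be the image of $K_{\{3,4,5\}}<E_5(H_2)$. These two subgroups commute. By Proposition \ref{prop:detect}, Lemma \ref{lem:angle} applies with $a_1+a_2=\frac7{10}\big(\frac34+\frac78\big)>1$.
\end{proof}

The last ingredient concerns the diagonal action of $\cA$ on $F_n^k$. Property (T) for semidirect products of this kind was observed in \cite{KNO}; what we need in addition is a constant that does not depend on $k$. Let $F'=\langle x_2,\dots,x_n\rangle$.

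\begin{lemma}\label{lem:push}
For $n\in\{4,5\}$ and $k\ge0$, the group $F_n^k\rtimes\cA$ has property (T), and $(F')^k$ detects it with constant $(n-1)/n$.
\end{lemma}

\begin{proof}
Let $\xi$ be an $\cA$-invariant unit vector. The vector $P_{F_n^k}\xi$ is invariant under the whole group, so it is enough to estimate $d_{F_n^k}(\xi)$.

Suppose first that $k=1$. Since $\cA$ contains the inner automorphisms, $w\mapsto\langle w\xi,\xi\rangle$ is a class function on $F_n$. So $\xi$ defines a tracial state $\tau$ on the von Neumann algebra generated by $F_n$. For $R\subset\{1,\dots,n\}$, this algebra contains $q_R=1-P_{\langle x_i:i\in R\rangle}$, and by symmetry $\tau(q_R)=g(|R|)$ for some function $g$. We have $q_{R\cup R'}=q_R\vee q_{R'}$ and $q_{R\cap R'}\le q_R\wedge q_{R'}$. Kaplansky's formula $\tau(p\vee q)+\tau(p\wedge q)=\tau(p)+\tau(q)$ then shows that $g$ is concave. As $g(0)=0$, we get $d_{F'}(\xi)\ge\frac{n-1}n\,d_{F_n}(\xi)$.

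For general $k$, let $P_i$ and $P_i'$ be the projections associated with $F_n$ and $F'$ in the $i$-th factor. The vectors $\xi_i=P_1\cdots P_{i-1}\xi$ are $\cA$-invariant. The projections $(1-P_i')P_1\cdots P_{i-1}$ are pairwise orthogonal, and lie below $1-P_1'\cdots P_k'$. Hence
$$d_{F_n^k}(\xi)=\sum_i\|(1-P_i)\xi_i\|^2\le\frac n{n-1}\sum_i\|(1-P_i')\xi_i\|^2\le\frac n{n-1}\,d_{(F')^k}(\xi).$$

Finally, for $w\in F'$ the element $wx_1$ lies in the $\cA$-orbit of $x_1$. So in each factor $\|w\xi-\xi\|\le2\|x_1\xi-\xi\|$ for all $w\in F'$. Thus $d_{(F')^k}$ tends to $0$ along almost invariant sequences of $\cA$-invariant unit vectors, and property (T) follows from Theorem \ref{thm:kno}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $H'=\langle x_6,\dots,x_n\rangle*H$ and $G_1=E_5(H')$. Let $G_2$ be generated by $\SAut(F_5)$ and the $t_e(w)$, with $e\in\{x_6^{\pm1},\dots,x_n^{\pm1}\}$ and $w\in F_5$. It is a quotient of $F_5^{2n-10}\rtimes\SAut(F_5)$. The groups $G_1$ and $G_2$ generate $E_n(H)$, because
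\begin{equation}\label{eq:comm}
t_{x_1}(g)\,t_e(x_1)\,t_{x_1}(g)^{-1}=t_e(x_1)\,t_e(g)
\end{equation}
whenever $g$ involves neither $x_1$ nor $e$.

Let $\Lambda_1<G_1$ consist of the automorphisms $x_1\mapsto g'x_1g$ with $g,g'\in F'*H'$, where $F'=\langle x_2,\dots,x_5\rangle$. It contains $K_{\{1\}}$, and it is normalized by the image $\Lambda_2$ of $(F')^{2n-10}$. By Propositions \ref{prop:detect} and \ref{prop:E5} and Lemma \ref{lem:push}, Lemma \ref{lem:angle} applies with $a_1+a_2=\frac7{20}+\frac45>1$.
\end{proof}

\subsection{Big classes}
We return to $A_\Gamma$. Let $X$ be a big class, let $L=\lk(X)$, and let $U$ be the set of vertices outside $X$ that dominate $X$. Every $w\in X\cup U$ commutes with $L$. Define $G_X<\SAut^0(A_\Gamma)$ to be generated by the following automorphisms, for $w\in X\cup U$:
\begin{itemize}
\item $c_{w,C}$, where $C$ is a component of $\Gamma-L$;
\item $t_{u^{\pm1}}(w)$, where $\{u\}$ is a component of $\Gamma-L$ and $u\ne w$.
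\end{itemize}
This list includes all generators with multiplier in $X$: a vertex dominated by $X$ cannot lie in $L$, as $X$ is not a clique. Note also that $\ad_w\in G_X$ for $w\in X\cup U$.

\begin{proposition}\label{prop:GX}
The group $G_X$ is generated by the generators with multiplier in $X$ together with the $t_{x^{\pm1}}(w)$, for $x\in X$ and $w\in U$. If $|X|\ge5$ or $U\subset L$, then $G_X$ has property (T).
\end{proposition}

\begin{proof}
Choose $X_0=\{x_1,\dots,x_n\}\subset X$ with $n=\min(|X|,5)$, and let $H$ be generated by $(X\cup U)-X_0$. Since $X_0$ and $H$ commute with $L$, the group $E_n(H)$ acts on $A_\Gamma$, fixing the vertices outside $X_0$. Let $G_1<G_X$ be its image.

The group $F_n=A_{X_0}$ acts on $A_\Gamma$ in several commuting ways. There is the action $g\mapsto c_{g,C}$ for each component $C$ of $\Gamma-L$ with $|C|\ge2$, and there are the two actions $g\mapsto t_{u^{\pm1}}(g)$ for each component $\{u\}$ with $u\notin X_0$. Together they give a homomorphism $F_n^k\rtimes\cA\to G_X$, for some $k$. Let $G_2$ be its image.

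We check that $G_X=\langle G_1,G_2\rangle$, which implies the first statement. Let $w\in(X\cup U)-X_0$. The transvections $t_{u^{\pm1}}(w)$ with $u\notin X_0$ are obtained from \eqref{eq:comm}, and the $c_{w,\{u\}}$ are products of transvections. For $|C|\ge2$, put $t=t_{x_1}(w)$ and $c=c_{x_1,C}$. Then $tct^{-1}=c\,c_{w,C}$ if $w\notin C$, and $tct^{-1}=c_{w,C}\,c_{w,\{x_1\}}\,c$ if $w\in C$. So $c_{w,C}\in\langle G_1,G_2\rangle$.

Let $\Lambda_1<G_1$ consist of the automorphisms $x_1\mapsto g'x_1g$ with $g,g'\in\langle F',H\rangle$, and let $\Lambda_2$ be the image of $(F')^k$. The group $\Lambda_2$ fixes $x_1$, preserves $\langle F',H\rangle$, and does not introduce $x_1$ into the images of other vertices. Hence it normalizes $\Lambda_1$. If $n=5$, Lemma \ref{lem:angle} applies with $a_1+a_2=\frac7{20}+\frac45$, as before.

Suppose that $n=4$ and $U\subset L$. Then $H=A_U$ is abelian and commutes with $X$. The image of $K$ is normal in $G_1$, and is a sum of copies of $\Z^4$. In each copy $\cA$ permutes the primitive vectors transitively, and every vector is a sum of two primitive ones. For $\cA$-invariant $\xi$ we therefore have
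$$d_{G_1}(\xi)^{1/2}=d_K(\xi)^{1/2}\le2\sum_{w\in U}\|t_{x_1}(w)\xi-\xi\|.$$
So $G_1$ has (T) by Theorem \ref{thm:kno}, and $\Lambda_1$ detects it with constant $\frac12$ by Lemma \ref{lem:flat}. Lemma \ref{lem:angle} applies with $a_1+a_2=\frac12+\frac34$.
\end{proof}

A big class $Y$ as in (B4) is said to \emph{fill} the SIL $(x,y,Z)$. In that case $x$ and $y$ dominate $Y$, and $Z$ is a component of $\Gamma-\lk(Y)$. So:
\begin{equation}\label{eq:fill}
\parbox{0.8\textwidth}{if $Y$ fills $(x,y,Z)$, then $G_Y$ contains every generator with multiplier $x$ or $y$ and support $Z$.}
\end{equation}
List the big classes as $X_1,\dots,X_r$, so that $\lk(X_i)\subsetneq\lk(X_j)$ implies $i<j$. Let $M_j<\SOut^0(A_\Gamma)$ be generated by the images of $G_{X_1},\dots,G_{X_j}$, with $M_0=1$, and put $M=M_r$.

\begin{lemma}\label{lem:normal}
If (B4) holds, then each $M_j$ is normal in $\SOut^0(A_\Gamma)$.
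\end{lemma}

\begin{proof}
We use induction on $j$. Put $X=X_j$, with $L$ and $U$ as above. Let $g$ be a generator with multiplier $w$ and support $D$. It suffices to show that $g$ lies in $M_j$ or normalizes $G_X$. If $w\in X$, or if $w\in U$ and $D\subset X$, then $g\in G_X$, so we exclude these cases.

We may assume that $g$ fixes $X$ pointwise and preserves $A_U$. If $w\in U$, this is automatic. If $w\notin X\cup U$, there is a vertex $\ell\in L-\st(w)$. As $X\cup U\subset\st(\ell)$, the set $(X\cup U)-\st(w)$ lies in the component $C_0$ of $\Gamma-\st(w)$ that contains $\ell$. In $\Out(A_\Gamma)$, the generator $c_{w,C_0}$ is the inverse of the product of the other partial conjugations with multiplier $w$, so we may discard it. No vertex of $X\cup U$ is dominated by $w$, so the remaining generators with multiplier $w$ fix $X\cup U$ pointwise.

It follows that $g^{\pm1}$ conjugates $t_{x^{\pm1}}(u)$ to $t_{x^{\pm1}}(g^{\pm1}(u))\in G_X$, for $x\in X$ and $u\in U$. By Proposition \ref{prop:GX}, it remains to consider a generator $g'$ with multiplier $x\in X$. Its support is a component of $\Gamma-L$.

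If $w\in L$, then the multipliers of $g$ and $g'$ commute and are fixed by both automorphisms, so $g$ and $g'$ commute.

Suppose that $w\notin L$. We claim that $D\cap L=\varnothing$. If $g$ is a partial conjugation, this holds because $L\subset\st(w)$ when $w\in U$, and $L\subset\st(w)\cup C_0$ otherwise. If $g$ is a transvection, it holds because $w$ is not adjacent to $X$, and so dominates no vertex of $L$. Being connected, $D$ lies in a component $C$ of $\Gamma-L$.

If $w\in C$, then $|C|\ge2$, and $g$ preserves $A_C$ and fixes all vertices outside $C$. Either $g'=c_{x,C}$, or $g'$ fixes $C$ pointwise and has support disjoint from $C$. In both cases $g$ and $g'$ commute.

If $w\notin C$, then $C\cap\st(w)=\varnothing$. So $D=C$ and $\partial C\subset L\cap\lk(w)$. For $w\in U$ this means that $g\in G_X$. For $w\notin U$, the triple $(x,w,C)$ is a SIL. It is filled by a big class $Y$ with $\lk(Y)\subset L\cap\lk(w)\subsetneq L$, and so $g\in M_{j-1}$ by \eqref{eq:fill}.
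\end{proof}

\begin{lemma}\label{lem:abelian}
If (B4) holds, then the image of $\IA$ in $\SOut^0(A_\Gamma)/M$ is abelian and is generated by partial conjugations.
\end{lemma}

\begin{proof}
The $\tau$-maps lie in $M$ by \eqref{eq:fill}. By Theorem \ref{thm:IA}, it remains to show that two partial conjugations $c_{x,C}$ and $c_{y,D}$ commute modulo $M$. This is clear if $x$ and $y$ are equal or adjacent. Otherwise, as in \cite{GPR}, we may work modulo inner automorphisms and assume that $y\notin C$ and $x\notin D$. If $C\cap D=\varnothing$, the two automorphisms commute. If not, then $C\subset D$, because $C$ is connected and avoids $\st(y)$; symmetrically $D\subset C$. So $(x,y,C)$ is a SIL, and both automorphisms lie in $M$ by \eqref{eq:fill}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, iii) $\Rightarrow$ i)}
Let $\Gamma$ be non-exceptional, and assume (B2), (B3) and (B4). Every $G_X$ has (T) by Proposition \ref{prop:GX}. By Lemma \ref{lem:normal}, $M$ is an iterated extension of quotients of these groups, so $M$ has (T).

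Every free class is big. Indeed, (B2) excludes classes of size two, and if $\{x,y,z\}$ were a free class then no big class could fill the SIL $(x,y,\{z\})$.

Consider an affine isometric action of $\SOut^0(A_\Gamma)$ on a Hilbert space, and call an element \emph{elliptic} if it generates a group with bounded orbits. We claim that $t_y(x)$ is elliptic whenever $y$ is not thin. If $[y]$ is free, this transvection lies in $G_{[y]}$. Otherwise $[y]$ is a clique with $k\ge3$ vertices, all of which commute with $x$. The transvections with support in $[y]$ and multiplier in $[y]\cup\{x\}$ then generate a copy of $\SL(k,\Z)$ or $\Z^k\rtimes\SL(k,\Z)$. In each case $t_y(x)$ lies in a group with (T), which proves the claim.

By \eqref{eq:basic}, the powers of a basic automorphism have the form $c_{y,D}^{-1}t^mc_{y,D}t^{-m}$ with $t$ elliptic. So basic automorphisms are elliptic, and by Lemma \ref{lem:basic} all partial conjugations are elliptic.

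The fixed set of $M$ is a non-empty invariant affine subspace. By Lemma \ref{lem:abelian}, $\IA$ acts on it through an abelian group generated by finitely many elliptic elements, and therefore has a fixed point there. The group $\SOut^0(A_\Gamma)$ acts on the common fixed set of $M$ and $\IA$ through a quotient of $\SAut^0(A_\Gamma)/\IA$, which has (T) by Theorem \ref{thm:amp}. So there is a global fixed point, and $\Out(A_\Gamma)$ has property (T).

Now assume (B5) as well. It is enough to show that $\Inn(A_\Gamma)$ has bounded orbits in every affine isometric action of $\Aut(A_\Gamma)$, since $\Out(A_\Gamma)$ then acts on its fixed set. Let $Y_1,\dots,Y_s$ be the classes that are minimal among the big ones, and let $W_i$ be the set of vertices dominating $Y_i$. By (B5), every non-central vertex lies in some $W_i$.

For $i\ne j$ we have $Y_j\subset\lk(Y_i)$, as otherwise $Y_i$ and $Y_j$ would dominate a common big class. A vertex $v\in W_i$ therefore satisfies $Y_j\subset\st(v)$, and $v\notin Y_j$ by minimality. So $v\in\lk(Y_j)$, and $v$ commutes with $W_j$. Thus $\Inn(A_\Gamma)$ is the product of the pairwise commuting subgroups $\langle\ad_w:w\in W_i\rangle<G_{Y_i}$, each of which has bounded orbits. \qed

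\section{Virtual indicability}\label{s:indic}

Property (T) excludes virtual indicability, and Theorem \ref{thm:torelli} shows that (B2) and (B3) are necessary for ii) in Theorem \ref{thm:main}. It remains to deal with (B4) and (B5), for an arbitrary graph. We follow the strategy of Guirardel and Sale \cite{GS}: choose a minimal configuration, pass to a free product, and act on the cohomology of a double cover in the manner of \cite{GL}.

\begin{lemma}\label{lem:cover}
Let $\Theta=\Theta_1\sqcup\dots\sqcup\Theta_r$ be a disjoint union of non-empty graphs, and let $x\in\Theta_1$ and $y\in\Theta_2$. Suppose that either
\begin{itemize}
\item[a)] $r=3$, and $G<\Out(A_\Theta)$ contains $c_{x,\Theta_3}c_{y,\Theta_3}$; or
\item[b)] $r=2$, and $G<\Aut(A_\Theta)$ contains $\ad_x\ad_y$.
\end{itemize}
If $G$ preserves the conjugacy class of $A_{\Theta_i}$ whenever $|\Theta_i|\ge2$, then $G$ is virtually indicable.
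\end{lemma}

\begin{proof}
Let $\chi:A_\Theta\to\{\pm1\}$ send every vertex to $-1$. Its stabilizer $G_0<G$ has finite index and contains the given element. Let $N$ be the space of cocycles $b:A_\Theta\to\Q_\chi$ that restrict to a coboundary on every $A_{\Theta_i}$. Equivalently, $b$ takes a constant value $b_i$ on the vertices of each $\Theta_i$. So $N\cong\Q^r$, and the coboundaries form the line spanned by $(1,\dots,1)$.

The condition on $A_{\Theta_i}$ is vacuous if $|\Theta_i|=1$, and it is unchanged if $A_{\Theta_i}$ is replaced by a conjugate. Hence the automorphisms representing $G_0$ preserve $N$, as well as its lattice of integral cocycles. Inner automorphisms act as $\pm1$ on $N/\langle(1,\dots,1)\rangle$. We obtain a homomorphism $G_0\to\PGL(2,\Z)$ from the action on this quotient in case a), and from the action on $N$ in case b).

If $u\in\Theta_i$ and $v\in\Theta_j$, then $b(u^{-1}vu)=2b_i-b_j$. So the given element adds $\pm2(b_1-b_2)$ to $b_3$ in case a), and to both coordinates in case b). Its image is a non-trivial unipotent, which has infinite order. Since $\PGL(2,\Z)$ is virtually free, $G_0$ is virtually indicable.
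\end{proof}

\begin{proposition}\label{prop:indic}
If (B4) fails, then $\Out(A_\Gamma)$ is virtually indicable. If (B5) fails, then $\Aut(A_\Gamma)$ is virtually indicable.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:amp} we may assume (B2). To treat the two statements together, we regard a pair $x,y$ violating (B5) as an unfilled triple $(x,y,Z)$ with $Z=\varnothing$. Given an unfilled triple, put
$$L=\partial Z,\qquad W=\{u\notin Z: L\subset\lk(u)\}.$$
No vertex of $W$ lies in $L$, so none is adjacent to $Z$. If $Z\neq\varnothing$, any two distinct non-adjacent vertices of $W$ form a SIL with $Z$.

\smallskip
\noindent\emph{Step 1.} We find an unfilled triple $(x,y,Z)$ and disjoint sets $\Theta_1\ni x$, $\Theta_2\ni y$ and $\Theta_3=Z$, with union $\Theta$, such that:
\begin{itemize}
\item[(a)] $\Theta_1\cup\Theta_2=\{u\in W:u\le x\text{ or }u\le y\}$;
\item[(b)] no edge joins two different sets $\Theta_i$;
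\item[(c)] if $|\Theta_i|\ge2$ and $w\in\Theta-\Theta_i$, then $\Theta_i$ lies in a single component of $\Gamma-\st(w)$.
\end{itemize}
If $\Gamma$ has a free class $\{x,y,z\}$ of size three, take the sets $\{x\}$, $\{y\}$ and $Z=\{z\}$. The conclusion for $\Out(A_\Gamma)$ will then imply the one for $\Aut(A_\Gamma)$. So assume that all free classes are big.

Fix $Z$, and choose an unfilled triple $(x,y,Z)$ that minimizes the number of vertices dominated by $x$ plus the number dominated by $y$. We have $x\not\sim y$, since otherwise $[x]$ would fill the triple. Put $\Theta_1=[x]\cap W$ and $\Theta_2=[y]\cap W$.

Let $u\in W$, with $u\le x$ and $u\ne y$. Then $u$ is not adjacent to $y$, and $\lk(u)\cap\lk(y)\subset\lk(x)\cap\lk(y)$. So $(u,y,Z)$ is unfilled, and $u\sim x$ by minimality. Together with the symmetric argument, this gives (a). An edge between $[x]$ and $[y]$ would make $x$ and $y$ adjacent, which gives (b).

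If $\Theta_i$ is connected, (c) follows from (b). Otherwise we may suppose that $i=1$ and that $[x]$ is big. If $\lk(x)\not\subset\st(w)$, then the vertices of $\Theta_1$ have a common neighbour outside $\st(w)$, and (c) holds. So suppose that $\lk(x)\subset\st(w)$. If $w\in\Theta_2$, then $\lk(x)\subset\lk(y)$. If $w\in Z$, then $\lk(x)\subset Z\cup L$, so $\lk(x)=L\subset\lk(y)$. In both cases $[x]$ fills the triple, which is a contradiction.

\smallskip
\noindent\emph{Step 2.} Let $\Gamma_1$ be the set of vertices dominated by some vertex of $\Theta$. Every generator preserves the normal closure of $\Gamma-\Gamma_1$, so we have a homomorphism $\SAut^0(A_\Gamma)\to\Aut(A_{\Gamma_1})$. It kills the generators with multiplier outside $\Gamma_1$.

A generator with multiplier $w\in\Theta$ preserves $A_\Theta$. If $|\Theta_i|\ge2$, it also maps $A_{\Theta_i}$ to a conjugate. This is clear for $w\in\Theta_i$. For $w\notin\Theta_i$ it follows from (c), which in particular shows that $w$ dominates no vertex of $\Theta_i$.

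If $Z=\varnothing$, then $\Gamma_1=\Theta$ by (a), and Lemma \ref{lem:cover}\,b) finishes the proof.

Suppose that $Z\ne\varnothing$, and let $w\in\Gamma_1-\Theta$. Then $w\notin L$, because a vertex of $L$ is adjacent to both $x$ and $y$, and no vertex of $\Theta$ has both $x$ and $y$ in its star. Hence $Z\cap\st(w)=\varnothing$.

We claim that some $\ell\in L$ lies outside $\st(w)$. If not, then $w\in W$. By (a), $w$ is dominated by neither $x$ nor $y$, so it is dominated by a vertex of $Z$. Then $\lk(w)\subset Z\cup L$, so $\lk(w)=L$ and $w\le x$, a contradiction.

The vertex $\ell$ is adjacent to all of $\Theta_1\cup\Theta_2$ and to the connected set $Z$. Therefore $\Theta-\st(w)$ lies in a single component of $\Gamma-\st(w)$. Moreover, every vertex of $\Theta$ has a neighbour in $Z\cup\{\ell\}$, and so is not dominated by $w$. Thus a generator with multiplier $w$ acts on $A_\Theta$ either trivially or as conjugation by $w$.

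We have shown that $\SAut^0(A_\Gamma)$ preserves the conjugacy class of $A_\Theta$ in $A_{\Gamma_1}$. Since $A_\Theta$ is a retract, its normalizer acts on it by inner automorphisms. Restriction therefore defines a homomorphism $\SOut^0(A_\Gamma)\to\Out(A_\Theta)$. The maps $c_{x,Z}$ and $c_{y,Z}$ are partial conjugations of $A_\Gamma$, so the image satisfies the hypotheses of Lemma \ref{lem:cover}\,a).
\end{proof}

This proves ii) $\Rightarrow$ iii) for both groups and for every graph, and completes the proof of Theorem \ref{thm:main}.

\end{document}
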